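\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cq}{\mathcal{C}_q}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\GG}{\mathcal{G}}

\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Comm}{Comm}

\title{Counting hyperbolic manifolds with the same cusp set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Long and Reid discovered non-arithmetic Fuchsian groups having the same cusps as the modular group. We show that this phenomenon occurs in all dimensions, and abundantly. Every non-uniform arithmetic lattice in $\mathrm{Isom}(\HH^n)$ shares its cusp set with at least $v^{av}$ pairwise non-commensurable non-arithmetic lattices of covolume at most $v$. For $n\ge 4$ no faster growth type is possible. For $n=3$ we obtain non-arithmetic Kleinian groups with the cusp set of any given Bianchi group. The lattices come from a graph-of-spaces construction in which the gluing maps are rational and the denominators grow slowly.
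\end{abstract}

\maketitle

\section{Introduction}

The \emph{cusp set} of a lattice in $\mathrm{Isom}(\HH^n)$ is the set of points of $\partial\HH^n$ fixed by its parabolic elements. It does not change upon passing to a subgroup of finite index. How much does it remember about the lattice?

The basic examples are arithmetic. Let $q$ be an isotropic quadratic form over $\QQ$ of signature $(n,1)$, where $n\ge2$, and identify $\partial\HH^n$ with the set of real isotropic lines of $q$. The cusp set of the group of integral isometries of $q$ is the set $\Cq$ of rational isotropic lines. Up to commensurability, all non-uniform arithmetic lattices arise in this way (see \cite{LiM}). For the standard form, $\Cq$ is the set of rational points on the unit sphere.

Extending the terminology of Long and Reid, we call a lattice \emph{pseudomodular} for $q$ if it is not arithmetic and its cusp set is exactly $\Cq$. In dimension two this means a non-arithmetic Fuchsian lattice with cusp set $\QQ\cup\{\infty\}$. The first examples were found in \cite{LR}, where it was asked whether there are only finitely many up to commensurability. This was answered by Lou, Tan and Vo \cite{LTV}:

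\begin{theorem}\label{thm:LTV}
There are infinitely many commensurability classes of pseudomodular Fuchsian groups.
\end{theorem}

These constructions are two-dimensional. They rely on explicit ideal polygons and on covering the real line by explicit intervals. To our knowledge it has remained open whether a single pseudomodular lattice exists in any dimension $n\ge3$, already for the cusp sets of the Bianchi groups.

Throughout, lattices are called \emph{commensurable} if one of them meets a conjugate of the other in a subgroup of finite index in both. Let $P_q(v)$ denote the number of commensurability classes that contain a torsion-free pseudomodular lattice for $q$ of covolume at most $v$. Our main result is:

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $q$ be any isotropic rational quadratic form of signature $(n,1)$. There is a constant $a=a(q)>0$ such that
$$
 P_q(v)\ge v^{av}
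$$
for all sufficiently large $v$.
\end{theorem}

So no non-uniform arithmetic lattice in $\mathrm{Isom}(\HH^n)$ is determined up to commensurability by its cusp set. For $n\ge4$ the number of \emph{all} hyperbolic $n$-manifolds of volume at most $v$ is bounded by $v^{bv}$, by a theorem of Burger, Gelander, Lubotzky and Mozes \cite{BGLM}. Hence:

\begin{cor}
If $n\ge4$ then there are constants $a,b>0$ such that
$$
 v^{av}\le P_q(v)\le v^{bv}
$$
for all sufficiently large $v$.
\end{cor}

Gelander and Levit \cite{GL} proved that the total number of commensurability classes has this growth type. The corollary says that prescribing an arithmetic cusp set does not lower it.

Taking $q=-\det$ on the Hermitian $2\times2$ matrices over an imaginary quadratic field gives:

\begin{cor}
For every imaginary quadratic field $K$ there are infinitely many commensurability classes of non-arithmetic Kleinian groups of finite covolume whose cusp set is $K\cup\{\infty\}$.
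\end{cor}

One may keep track of the sizes of the horoballs as well. Fix a point $o\in\HH^n$. For a lattice $\Delta$ with cusp set $\Cq$, choose a $\Delta$-invariant family of horoballs, one at each cusp point. Let $\log h_\Delta(\xi)$ be the signed distance from $o$ to the horoball at $\xi$. The function $h_\Delta$ is well defined up to a bounded factor. For the arithmetic lattice it is the usual height $h$ of a rational point.

\begin{theorem}\label{thm:heights}
Let $\varepsilon>0$. Theorem \ref{thm:main} remains true, with $a$ depending also on $\varepsilon$, if one counts only those lattices $\Delta$ for which there is a constant $C$ with
$$
 C^{-1}h(\xi)^{1-\varepsilon}\le h_\Delta(\xi)\le C\,h(\xi)^{1+\varepsilon}
 \qquad\text{for all }\xi\in\Cq .
$$
\end{theorem}

\begin{remark}
For $n\ge3$ one cannot take $\varepsilon=0$. If $h_\Delta/h$ is bounded above and below, then the complements of the two horoball families are quasi-isometric. The rigidity theorem of Schwartz \cite{Sc} then forces $\Delta$ to be arithmetic.
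\end{remark}

\begin{remark}
For $n=2$, Theorem \ref{thm:main} gives a new proof of Theorem \ref{thm:LTV} together with a super-exponential count. We claim no upper bound for $P_q(v)$ when $n$ is $2$ or $3$.
\end{remark}

{\bf Sources and strategy:}
The scheme is that of \cite{GL}, which builds on the gluing construction of Gromov and Piatetski-Shapiro \cite{GPS}. Arithmetic pieces are assembled along a Schreier graph of the free group, and a special piece is placed at exactly one vertex. This piece prevents different graphs from giving commensurable manifolds. In \cite{GL} the pieces are told apart because they come from non-commensurable quadratic forms. That device is not available here, since our lattices have to preserve the rational points of one form.

We therefore mark the special vertex $p$-adically. Its piece has two mirrors, and the product of the two reflections is rational but not integral at a prime $p$. Doubling an arithmetic piece along two rational hyperplanes is an idea of Agol \cite{Ag}, developed in \cite{BT,Th}. There the hyperplanes are very close, so as to create a short geodesic. We do the opposite, and push the mirrors far apart while keeping the denominators of the reflections fixed.

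Now follow a geodesic ray towards a rational point. The height of that point, as seen from the moving observer, decays like $e^{-t}$, and each mirror multiplies it by a bounded factor. If mirrors are rare then the decay wins, and the ray has to end in a cusp. Descent on heights is also what drives the examples of \cite{LR,LTV}; see \cite{Mc} for its use over quadratic fields. In our setting mirrors do accumulate inside the cusps, but there their reflections multiply to unipotent elements, whose powers have bounded denominators.

Finally, the non-integral element can only live near the special vertex. This bounds the index of each of our lattices in its commensurator, and so each commensurability class accounts for only exponentially many graphs.

\section{An arithmetic prelude}

Let $V=\QQ^{n+1}$, and write $q(x)=(x,x)$. Fix a lattice $L\subset V$ on which the bilinear form is integral. We take $\HH^n$ to be one sheet of $\{x\in V\otimes\RR: q(x)=-1\}$. Let $G=\mathrm{Isom}(\HH^n)$ be the group of isometries of $V\otimes\RR$ preserving this sheet. Let $G(\QQ)$ and $G(\ZZ)$ be the subgroups preserving $V$ and $L$ respectively.

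The \emph{denominator} $\den(g)$ of $g\in G(\QQ)$ is the least positive integer $N$ with $NgL\subset L$. Note that $\den(gg')$ divides $\den(g)\den(g')$.

\begin{definition}
A lattice $\Delta\le G(\QQ)$ has \emph{$\kappa$-small denominators} if there is a constant $C$ such that
$$
 \den(\delta)\le Ce^{\kappa\, d(o,\delta o)}\qquad\text{for all }\delta\in\Delta .
$$
\end{definition}

This does not depend on the choice of $o$. The following criterion is the reason for the definition.

\begin{prop}\label{prop:criterion}
Let $\Delta\le G(\QQ)$ be a lattice with $\kappa$-small denominators, where $0<\kappa<1$. Then the cusp set of $\Delta$ is $\Cq$. Moreover, there is a constant $C$ with
$$
 |\log h(\xi)-\log h_\Delta(\xi)|\le\kappa\log h_\Delta(\xi)+C
 \qquad\text{for all }\xi\in\Cq .
$$
\end{prop}

\begin{proof}
Every cusp point is fixed by a unipotent element $g\neq1$ of $\Delta$. The corresponding isotropic line is the image of $(g-1)^2$, so it is rational.

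Conversely, let $x\in L$ be a non-zero isotropic vector, and suppose that $[x]$ is not a cusp point. Since $\Delta$ is a lattice, the ray from $o$ to $[x]$ projects to a ray in $\Delta\backslash\HH^n$ that returns to some compact set at arbitrarily large times. So there are $\delta_j\in\Delta$ with $\delta_jo$ at bounded distance from the ray and $t_j=d(o,\delta_jo)\to\infty$. The function $\log|(\cdot,x)|$ is a Busemann function at $[x]$. Hence $|(\delta_jo,x)|=O(e^{-t_j})$. The vectors
$$
 x_j=\den(\delta_j^{-1})\,\delta_j^{-1}x
$$
are non-zero isotropic vectors of $L$, and $|(o,x_j)|=O(e^{(\kappa-1)t_j})$ tends to $0$. The form $q(y)+2(o,y)^2$ is positive definite, so $x_j\to0$. This is impossible because $L$ is discrete.

For the last claim, choose primitive vectors $x_1,\ldots,x_k\in L$ representing the $\Delta$-orbits in $\Cq$. We may take $h_\Delta([\delta x_i])=|(o,\delta x_i)|$, and $h([x])=|(o,x)|$ for primitive $x\in L$. The function $h_\Delta$ is bounded below. The stabilizer of a cusp point acts cocompactly on the horospheres centered there. So each $\xi\in\Cq$ can be written as $[\delta x_i]$ with
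$$
 d(o,\delta o)\le\log h_\Delta(\xi)+O(1).
$$
Let $x=\mu\,\delta x_i$ be a primitive vector on $\xi$, so that $|\mu|=h(\xi)/h_\Delta(\xi)$. The vector $\den(\delta)\delta x_i$ is an integer multiple of $x$, and $\den(\delta^{-1})\delta^{-1}x$ is an integer multiple of $x_i$. Therefore $\den(\delta^{-1})^{-1}\le|\mu|\le\den(\delta)$, and the estimate follows.
\end{proof}

Given a prime $p$ and $g\in G(\QQ)$, let $\rho(g)$ be the largest $p$-adic absolute value of an eigenvalue of $g$. It depends only on the characteristic polynomial of $g$, and it satisfies
\begin{equation}\label{eq:rho}
 \rho(g^k)=\rho(g)^k\quad(k\ge1),\qquad \rho(g)\le|\den(g)|_p^{-1}.
\end{equation}

As in \cite{GL}, the super-exponential growth comes from the free group $F$ of rank two (see \cite[Ch.~2]{LS}):

\begin{theorem}\label{thm:free}
For every $d\ge1$, the group $F$ has at least $d^{d/2}$ subgroups of index $d$.
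\end{theorem}

\section{Graphs of spaces with one special vertex}\label{sec:graphs}

We write $r_U$ for the reflection in a hyperplane $U\subset\HH^n$. Two hyperplanes are \emph{tangent} if they are disjoint and have a common ideal point. A \emph{chamber} of a locally finite family of disjoint hyperplanes is the closure of a complementary component. Its \emph{walls} are the members of the family lying in its boundary.

\medskip

{\bf The ingredients:} Fix $0<\kappa<1$. In this section we assume that we have a prime $p$, a positive integer $c$ with $P=|c|_p^{-1}>1$, and the following data. They will be constructed in Section \ref{sec:construction}.

\begin{itemize}
\item[(B1)] A locally finite family $\VV$ of hyperplanes. For $U\in\VV$ the reflection $r_U$ lies in $G(\QQ)$ and $\den(r_U)$ divides $c$. Any two distinct members of $\VV$ are tangent or at distance at least
$$
 D=10\kappa^{-1}\log c .
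$$
If $U,U'\in\VV$ are tangent then $r_UU'\in\VV$.
\item[(B2)] A torsion-free orientation-preserving subgroup $\Gamma\le G(\ZZ)$ of finite index that preserves $\VV$, and two hyperplanes $W,W'\in\VV$. Their stabilizers $A,A'\le\Gamma$ do not exchange the two sides, and act on $W,W'$ with finite covolume. The element $\gamma_0=r_Wr_{W'}$ satisfies $\rho(\gamma_0)=P$.
\item[(B3)] A chamber $Y$ of the family $\Gamma W\cup\Gamma W'$ having both $W$ and $W'$ as walls, and a homomorphism $\theta:\Gamma\to F$. This homomorphism is trivial on $A$ and $A'$, and it maps the stabilizer $\Gamma_Y$ of $Y$ onto $F$.
\end{itemize}

Put $v_0=\vol(\Gamma\backslash\HH^n)$.

\begin{definition}\label{def:lattices}
Let $H\le F$ be a subgroup of finite index and let $\Gamma_H=\theta^{-1}(H)$. Let $X_H$ be the chamber of the family $\Gamma_HW\cup\Gamma_HW'$ that contains $Y$, and let $\Pi_H$ be its stabilizer in $\Gamma_H$. We define $\Delta_H$ to be the group generated by $\Pi_H$ and the reflections in the walls of $X_H$. Its orientation-preserving subgroup is denoted $\Delta_H^+$.
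\end{definition}

\begin{remark}
Here is the picture behind the definition. Our $\theta$ will be dual to two disjoint totally geodesic hypersurfaces in $\Gamma\backslash\HH^n$. Cutting along them gives a block with four boundary components, and $\Gamma_H\backslash\HH^n$ consists of copies of this block glued along the Schreier graph of $H$. We cut the copy at the base vertex, and only that copy, along the images of $W$ and $W'$. The manifold $\Delta_H^+\backslash\HH^n$ is the double of the resulting component $\Pi_H\backslash X_H$.
\end{remark}

The walls of $X_H$ are pairwise disjoint and locally finite. So the reflections in them generate a discrete group $R_H$ with fundamental domain $X_H$ (see \cite{Vi}). The translates of $X_H$ under $R_H$ tile $\HH^n$, and the walls of this tiling are pairwise disjoint. The group $\Pi_H$ normalizes $R_H$. Hence $\Delta_H=R_H\rtimes\Pi_H$ is discrete, it permutes the tiles, and the stabilizer of $X_H$ in it is $\Pi_H$.

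Suppose that $X_H$ and $\delta X_H$ are separated by exactly $s$ walls $U_1,\ldots,U_s$ of the tiling, listed in order. Then
\begin{equation}\label{eq:word}
 \delta=r_1\cdots r_s\,\pi,\qquad U_i=r_1\cdots r_{i-1}W_i,
\end{equation}
where $\pi\in\Pi_H$, each $W_i$ is a wall of $X_H$, $r_i=r_{W_i}$, and $W_i\neq W_{i+1}$.

\begin{lemma}\label{lem:basic}
Let $H\le F$ have index $d$.
\begin{enumerate}
\item $\Delta_H\le G(\QQ)$ is a lattice of covolume at most $dv_0$. The subgroup $\Delta_H^+$ is torsion-free and has index two.
\item $\Delta_H$ contains $A$, $A'$ and $\gamma_0$, and is not arithmetic.
\item The walls of the tiling fall into at most four $\Delta_H$-orbits. Each orbit contains a member of $\Gamma W\cup\Gamma W'$ whose stabilizer in $\Gamma$ lies in $\Delta_H$.
\item $H=\theta(\Delta_H\cap\Gamma_Y)$. In particular, distinct subgroups $H$ give distinct groups $\Delta_H$.
\end{enumerate}
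\end{lemma}

\begin{proof}
(1) The covolume of $\Delta_H$ is the volume of $\Pi_H\backslash X_H$, and the interior of this quotient embeds in $\Gamma_H\backslash\HH^n$. Since $\Pi_H$ acts freely, the stabilizer in $\Delta_H$ of a point of $X_H$ is trivial or is generated by one reflection. So $\Delta_H^+$ is torsion-free.

(2), (3) Let $U$ be a wall of $X_H$. Its stabilizer in $\Gamma$ is conjugate to $A$ or to $A'$. It therefore lies in $\ker\theta\le\Gamma_H$ and preserves each side of $U$, so it lies in $\Pi_H$. If an element of $\Gamma_H$ takes one wall of $X_H$ to another, and matches the sides facing $X_H$, then it belongs to $\Pi_H$. There are at most two $\Gamma_H$-orbits of walls, each with two sides, and this proves (3).

Both $W$ and $W'$ are walls of $X_H$, so $A,A'$ and $\gamma_0$ lie in $\Delta_H$. As $\rho(\gamma_0)>1$, some eigenvalue $\mu$ of $\gamma_0$ is not an algebraic integer. Being a product of two reflections, $\gamma_0$ also has the eigenvalue $1$. So $\mu$ is an eigenvalue of $\Ad(\gamma_0)$, which is the action of $\gamma_0$ on $\bigwedge^2(V\otimes\RR)$. In an arithmetic lattice all adjoint eigenvalues are algebraic integers.

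(4) An element of $\Gamma_Y$ preserves $Y\subset X_H$. If it lies in $\Gamma_H$ or in $\Delta_H$ then it preserves $X_H$, and so it lies in $\Pi_H$. Thus $\Delta_H\cap\Gamma_Y=\Gamma_H\cap\Gamma_Y$. By (B3) the image of this group under $\theta$ is $H$.
\end{proof}

\subsection{Denominators}

\begin{prop}\label{prop:small}
Every lattice $\Delta_H$ has $\kappa$-small denominators.
\end{prop}

\begin{proof}
Take $o$ in the interior of $X_H$, let $\delta\in\Delta_H$, and put $t=d(o,\delta o)$. Write $\delta$ as in \eqref{eq:word}. The segment $[o,\delta o]$ crosses $U_1,\ldots,U_s$ in this order. We claim that for each $1\le i\le s-2$ at least one of the following holds:
\begin{enumerate}
\item[(a)] $d(U_i,U_{i+2})\ge D$;
\item[(b)] $W_i=W_{i+2}$, and this hyperplane is tangent to $W_{i+1}$.
\end{enumerate}
The isometry $(r_1\cdots r_i)^{-1}$ takes $U_i,U_{i+1},U_{i+2}$ to
$$
 W_i,\qquad W_{i+1},\qquad r_{i+1}W_{i+2},
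$$
and the middle hyperplane separates the other two. Suppose that (a) fails. Then $W_{i+1}$ is at distance less than $D$ from both $W_i$ and $W_{i+2}$, so by (B1) it is tangent to both. By (B1) again, $r_{i+1}W_{i+2}$ belongs to $\VV$, and hence it is tangent to $W_i$ at some ideal point $\xi$. The hyperplane $W_{i+1}$ separates these two, so it passes through $\xi$. Then $r_{i+1}$ fixes $\xi$, and $W_{i+2}$ passes through $\xi$ too. Among three disjoint hyperplanes through one ideal point, one separates the other two, so they cannot all be walls of $X_H$. Thus $W_i=W_{i+2}$, which proves the claim.

Let $J$ be the set of indices for which (a) holds. For $i\in J$, the part of $[o,\delta o]$ between $U_i$ and $U_{i+2}$ has length at least $D$. These open subsegments cover each point at most twice, so $|J|\le 2t/D$.

Cut the word $r_1\cdots r_s$ between $r_{i+1}$ and $r_{i+2}$ for every $i\in J$. This leaves at most $|J|+1$ subwords. Any three consecutive letters of a subword satisfy (b). So each subword either has length at most two, or alternates between two reflections $r,r'$ in tangent hyperplanes.

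In the first case its denominator divides $c^2$. In the second case it equals $(rr')^k$ or $(rr')^kr$. The element $rr'$ is a parabolic translation, so $\nu=rr'-1$ satisfies $\nu^3=0$, and
$$
 (rr')^k=1+k\nu+\binom k2\nu^2 .
$$
Since $c^2\nu L\subset L$, the denominator of $(rr')^k$ divides $c^4$ for every $k$. So every subword has denominator at most $c^5$. As $\den(\pi)=1$, we conclude that
$$
 \den(\delta)\le c^{5(1+2t/D)}=c^5e^{\kappa t}.\qedhere
$$
\end{proof}

\subsection{Commensurability}

The next statement takes the place of the non-commensurability criterion of \cite{GL}. It is weaker, but it suffices for counting.

\begin{prop}\label{prop:classes}
There is a constant $C$ such that, for every $d$, each commensurability class contains $\Delta_H$ for at most $C^d$ subgroups $H\le F$ of index $d$.
\end{prop}

We quote three results.
\begin{itemize}
\item (Margulis \cite[Ch.~IX]{Ma}) A non-arithmetic lattice $\Delta\le G$ has finite index in its commensurator $\Comm(\Delta)$.
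\item (Zassenhaus, Kazhdan--Margulis; see \cite[Ch.~VIII]{Ra}) There is a neighborhood $B$ of $0$ in the Lie algebra $\mathfrak g$ of $G$ such that, for every discrete $\Lambda\le G$, the set $\{Z\in B:\exp Z\in\Lambda\}$ generates a nilpotent Lie algebra.
\item (Gelander \cite{Ge}) There is a constant $C_0$ such that every lattice $\Lambda\le G$ is generated by at most $C_0\vol(\Lambda\backslash\HH^n)+1$ elements.
\end{itemize}
The last result is stated in \cite{Ge} for connected groups; apply it to $\Lambda\cap G^\circ$. We normalize the Haar measure of $G$ so that it projects to the volume on $\HH^n$.

Let $S$ be a finite symmetric generating set of the group $\langle A,A'\rangle$. By Lemma \ref{lem:basic}, $S\subset\Delta_H$ for every $H$. We need two lemmas. The first is a variant of an argument of Wang \cite{Wa}.

\begin{lemma}\label{lem:packing}
There is a relatively compact open neighborhood $O$ of the identity in $G$ with the following property. For every discrete $\Lambda\le G$, the sets $gO$ are pairwise disjoint as $g$ ranges over
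$$
 E(\Lambda)=\{g\in G: gSg^{-1}\subset\Lambda\}.
$$
\end{lemma}

\begin{proof}
Since $\gamma_0$ is not unipotent, $W$ and $W'$ are distinct and not tangent. So $\partial W$ and $\partial W'$ are disjoint spheres, and both lie in the limit set of $\langle S\rangle$. This group is therefore non-elementary and preserves no proper totally geodesic subspace. It follows that its Zariski closure contains $G^\circ$ (see \cite{CG}). As $\mathfrak g$ is simple, $\Ad\langle S\rangle$ acts on it irreducibly.

Choose a neighborhood $B'$ of $0$ in $\mathfrak g$ such that $\Ad(w)B'\subset B$ for all words $w$ of length at most $\dim\mathfrak g$ in $S$. We may assume that $\exp$ is a diffeomorphism on $B$. Put $\Omega=\exp B'$.

Let $\Lambda'$ be a discrete group containing $S$, and suppose that $\exp Z\in\Lambda'$ for some non-zero $Z\in B'$. The spans of the sets $\{\Ad(w)Z:|w|\le j\}$ increase strictly with $j$ until they become invariant. By irreducibility the span equals $\mathfrak g$ for $j=\dim\mathfrak g$. This makes $\mathfrak g$ nilpotent, which is absurd. So $\Lambda'\cap\Omega=\{1\}$. Also, no non-trivial element of $\Omega$ commutes with $S$, since its logarithm would be fixed by $\Ad\langle S\rangle$.

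Choose $O$ so small that $\omega\in\Omega$ and $s^{-1}\omega s\omega^{-1}\in\Omega$ for all $\omega\in OO^{-1}$ and $s\in S$. Suppose that $gO$ meets $g'O$, where $g,g'\in E(\Lambda)$. Then $\omega=g^{-1}g'$ lies in $OO^{-1}$. The group $\Lambda'=g^{-1}\Lambda g$ contains both $S$ and $\omega S\omega^{-1}$. So the elements $s^{-1}\omega s\omega^{-1}$ lie in $\Lambda'\cap\Omega$ and are trivial. Thus $\omega$ commutes with $S$, and $\omega=1$.
\end{proof}

The second lemma is where we use the fact that there is only one special vertex.

\begin{lemma}\label{lem:index}
There is a constant $I_0$ such that $[\Comm(\Delta_H):\Delta_H]\le I_0$ for all subgroups $H\le F$ of finite index.
\end{lemma}

\begin{proof}
By Margulis' theorem and Lemma \ref{lem:basic}, each $\Comm(\Delta_H)$ is a lattice, and so it is countable. We may therefore choose $o\in\HH^n$ such that, for every $H$, the orbit $\Comm(\Delta_H)\,o$ avoids the walls of the tiling associated with $H$. Put
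$$
 t_0=d(o,\gamma_0o)+\sup_{\omega\in O}d(o,\omega o).
$$

Fix $H$, and write $\Delta=\Delta_H$, $\Lambda=\Comm(\Delta)$ and $I=[\Lambda:\Delta]$. For $\lambda\in\Lambda$, let $s(\lambda)$ be the number of walls of the tiling that separate $\lambda o$ from $\lambda\gamma_0o$. It depends only on the coset $\Delta\lambda$. We estimate the sum
$$
 \Sigma=\sum_{\Delta\lambda\in\Delta\backslash\Lambda}s(\lambda)
$$
from both sides.

Right multiplication by $\gamma_0$ permutes the $I$ cosets. Consider a cycle of length $k$ through $\Delta\lambda$, and put
$$
 \delta=\lambda\gamma_0^k\lambda^{-1}\in\Delta,\qquad
 s=s(\lambda)+s(\lambda\gamma_0)+\cdots+s(\lambda\gamma_0^{k-1}).
$$
At most $s$ walls separate $\lambda o$ from $\delta\lambda o=\lambda\gamma_0^ko$. By \eqref{eq:word}, $\delta$ is conjugate in $\Delta$ to a product of at most $s$ reflections in members of $\VV$ and an element of $\Pi_H$. By (B1) and \eqref{eq:rho} we get $\rho(\delta)\le P^s$. On the other hand, $\delta$ has the same characteristic polynomial as $\gamma_0^k$, so $\rho(\delta)=P^k$. Thus $k\le s$. Summing over the cycles gives $I\le\Sigma$.

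Now $\Sigma$ is the number of $\Delta$-orbits of pairs $(\lambda,U)$, where $\lambda\in\Lambda$ and $U$ is a wall separating $\lambda o$ from $\lambda\gamma_0o$. By Lemma \ref{lem:basic}(3) we may take $U$ among at most four fixed members of $\Gamma W\cup\Gamma W'$, whose stabilizers $A_U\le\Gamma$ lie in $\Delta$. For such a pair, $\lambda O\cdot o$ lies in the $t_0$-neighborhood $N_{t_0}(U)$ of $U$. Since $S\subset\Lambda$ we have $\Lambda\subset E(\Lambda)$, so by Lemma \ref{lem:packing} the sets $\lambda O$ are pairwise disjoint. For a given $U$, the number of cosets $A_U\lambda$ that occur is therefore at most
$$
 \vol\bigl(A_U\backslash N_{t_0}(U)\bigr)/\vol(O).
$$
This is finite by (B2). It is unchanged when $U$ is moved by $\Gamma$, so it takes at most two values, and these do not depend on $H$. Hence $\Sigma$ is bounded independently of $H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:classes}]
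Consider the subgroups $H$ of index $d$ for which $\Delta_H$ lies in a given commensurability class. The groups $\Comm(\Delta_H)$ are all conjugate to a single lattice $\Lambda$, of covolume at most $dv_0$, and they all contain $S$.

A conjugate $g^{-1}\Lambda g$ contains $S$ exactly when $g\in E(\Lambda)$, and it depends only on the coset $\Lambda g$. The set $E(\Lambda)$ is invariant under left multiplication by $\Lambda$. By Lemma \ref{lem:packing} it consists of at most $dv_0/\vol(O)$ cosets. This bounds the number of possibilities for $\Comm(\Delta_H)$.

Each of these groups is generated by at most $r=C_0dv_0+1$ elements. Counting homomorphisms to symmetric groups shows that it has at most $I_0\,(I_0!)^{r}$ subgroups of index at most $I_0$. By Lemma \ref{lem:index}, $\Delta_H$ is one of these subgroups, and by Lemma \ref{lem:basic}(4) it determines $H$. The number of subgroups $H$ is thus at most
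$$
 \frac{dv_0}{\vol(O)}\cdot I_0\,(I_0!)^{C_0dv_0+1},
$$
which is bounded by $C^d$ for a suitable constant $C$.
\end{proof}

\section{Constructing the ingredients}\label{sec:construction}

It remains to produce the data (B1)--(B3). We first deal with the arithmetic, and then with the homomorphism to the free group.

\subsection{Widely spaced rational mirrors}

Hyperplanes will be kept apart by a congruence condition, as in Millson's work \cite{Mi}. The point is that the modulus $\ell$ can be increased without affecting the denominators of the reflections.

Choose $e\in L$ with $m=q(e)>0$. If $n=2$ we also require $e^\perp$ to be anisotropic. This can be arranged, because an isotropic form represents every rational number, while $e^\perp$ is isotropic for only one square class of $m$.

The isotropic vectors span $V$, so there is an isotropic $z\in L$ with $(e,z)\ne0$. As $n\ge2$, there is $w\in L$ with $(w,z)=0$ and $q(w)\neq0$. Fix a prime $p$ that does not divide $2m\,q(w)\,(e,z)$, and set
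$$
 c=mp^4,\qquad P=p^4,\qquad D=10\kappa^{-1}\log c .
$$
Only now do we choose a positive integer $\ell$, prime to $p$, such that
$$
 \ell^2\ge2mp^4(1+\cosh D).
$$
Let
$$
 \mathcal N=\{y\in e+\ell p^{-2}L:\ q(y)=m\},
$$
and let $\VV$ be the family of hyperplanes $y^\perp\cap\HH^n$ with $y\in\mathcal N$.

\begin{lemma}\label{lem:B1}
The family $\VV$ satisfies (B1). Moreover, if $y\in\mathcal N$ then $-y\notin\mathcal N$.
\end{lemma}

\begin{proof}
The set $\mathcal N$ consists of vectors of fixed norm in the lattice $p^{-2}L$, so $\VV$ is locally finite. The reflection in $y^\perp$ is $x\mapsto x-2(x,y)y/m$, and its denominator divides $mp^4$.

For $y,y'\in\mathcal N$ we have
$$
 2m-2(y,y')=q(y-y')\in\ell^2p^{-4}\ZZ .
$$
So either $(y,y')=m$, or $|(y,y')|\ge m\cosh D$. In particular $y'\neq-y$. In the second case the two hyperplanes are at distance at least $D$. In the first case they are equal or tangent. The reflection in $y^\perp$ then takes $y'$ to $-(2y-y')$, and $2y-y'$ belongs to $\mathcal N$.
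\end{proof}

Next we exhibit a non-integral member of $\mathcal N$. Put $w'=2\ell w/p$. The unipotent map
$$
 x\longmapsto x+(x,z)w'-(x,w')z-\tfrac12q(w')(x,z)z
$$
is a rational isometry of $q$. Let $u$ be the image of $e$ under it. Then $u\in\mathcal N$, and
$$
 (e,u)=m-2\ell^2q(w)(e,z)^2p^{-2},\qquad\text{so}\qquad|(e,u)|_p=p^2 .
$$

For $N\ge1$, let $\Gamma(N)$ be the subgroup of $G(\ZZ)$ acting trivially on $L/NL$. Put $\Gamma_1=\Gamma(\ell p^2)$. This group is torsion-free by Minkowski's lemma, and it consists of elements of determinant one. For $\gamma\in\Gamma_1$ and $y\in\mathcal N$ we have $\gamma y-y\in\ell L$. So $\Gamma_1$ preserves $\mathcal N$. By Lemma \ref{lem:B1}, no element of $\Gamma_1$ exchanges the two sides of a member of $\VV$.

Let $\mathcal U\subset\VV$ be the family of hyperplanes orthogonal to vectors of $\Gamma_1e\cup\Gamma_1u$. We call them of the \emph{first} and of the \emph{second kind} accordingly.

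\begin{lemma}\label{lem:B2}
The stabilizer in $\Gamma_1$ of each $U\in\mathcal U$ acts on $U$ with finite covolume. If $W$ is of the first kind and $W'$ is of the second kind, then $\rho(r_Wr_{W'})=p^4$.
\end{lemma}

\begin{proof}
The restriction of $q$ to the subspace spanned by $U$ is rationally equivalent to its restriction to $e^\perp$. This form has signature $(n-1,1)$, and it is anisotropic if $n=2$. The first claim is thus the theorem of Borel and Harish-Chandra \cite{BHC}.

Let $y\in\Gamma_1e$ and $y'\in\Gamma_1u$ be the normal vectors of $W$ and $W'$. Then $(y,y')\in(e,u)+\ZZ$, so $|(y,y')|_p=p^2$. The element $r_Wr_{W'}$ is trivial on the orthogonal complement of the plane spanned by $y$ and $y'$. On that plane it has determinant $1$ and trace $4(y,y')^2/m^2-2$. This trace has $p$-adic absolute value $p^4$, so the two eigenvalues have absolute values $p^4$ and $p^{-4}$.
\end{proof}

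\subsection{The free quotient}

We obtain $\theta$ from the dual graph of $\mathcal U$ in a congruence cover, in the spirit of Lubotzky \cite{Lu}. Let $T$ be the tree whose vertices are the chambers of $\mathcal U$ and whose edges are the members of $\mathcal U$. The group $\Gamma_1$ acts on $T$ without inversions and with finite quotient.

\begin{lemma}\label{lem:valence}
There is a normal subgroup $\Gamma\le\Gamma_1$ of finite index such that every vertex of the finite graph $\GG=\Gamma\backslash T$ is incident to at least five distinct edges.
\end{lemma}

\begin{proof}
We first check that every chamber $X$ has infinitely many walls. Let $U$ be one of them. The quotient of $X$ by its stabilizer in $\Gamma_1$ has finite volume, so $X$ is not a half-space. Hence it has a second wall $U'$. The stabilizer of $U$ preserves $X$. Each of its finite-index subgroups has limit set $\partial U$ by Lemma \ref{lem:B2}, and so cannot preserve $U'$. The orbit of $U'$ under the stabilizer of $U$ is therefore an infinite set of walls of $X$.

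Take one chamber from each $\Gamma_1$-orbit, and five walls of each of these chambers. Let $N$ be a multiple of $\ell p^2$ such that, for each of these chambers, the five normal vectors in $\mathcal N$ are distinct modulo $Np^{-2}L$. The five walls then lie in distinct orbits of $\Gamma=\Gamma(N)$. Since $\Gamma$ is normal in $\Gamma_1$, every chamber has five walls with this property.
\end{proof}

The tree $T$ is connected and has edges of both kinds. So some chamber $X_0$ has a wall $W$ of the first kind and a wall $W'$ of the second kind. By Lemma \ref{lem:B2} and the discussion before it, $\Gamma$, $W$ and $W'$ satisfy (B2).

Delete from $\GG$ the two edges corresponding to $W$ and $W'$, and let $\GG_0$ be the component containing the image of $X_0$. Every vertex of $\GG_0$ has valence at least three, so $\pi_1(\GG_0)$ is free of rank at least two. Choose a maximal subtree of $\GG_0$ and extend it to one of $\GG$. Send two of the edges of $\GG_0$ outside this subtree to the generators of $F$, and all other edges of $\GG$ to the identity. This defines a homomorphism $\pi_1(\GG)\to F$ that maps $\pi_1(\GG_0)$ onto $F$. Let $\theta$ be the composition
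$$
 \Gamma\longrightarrow\pi_1(\GG)\longrightarrow F,
$$
where the first arrow sends $\gamma$ to the image in $\GG$ of the path in $T$ from $X_0$ to $\gamma X_0$. The first arrow is trivial on all stabilizers of vertices and edges of $T$. In particular $\theta$ is trivial on $A$ and $A'$.

Let $Y$ be the chamber of $\Gamma W\cup\Gamma W'$ containing $X_0$. Both $W$ and $W'$ are walls of $Y$. A loop in $\GG_0$ lifts to a path in $T$ from $X_0$ to some $\gamma X_0$ that crosses no member of $\Gamma W\cup\Gamma W'$. Such a $\gamma$ preserves $Y$. Hence $\theta(\Gamma_Y)=F$, and (B3) holds.

\section{Concluding the proofs of Theorems \ref{thm:main} and \ref{thm:heights}}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:heights}]
Given $\varepsilon>0$, choose $0<\kappa<1$ with $(1-\kappa)^{-1}\le1+\varepsilon$. Then also $(1+\kappa)^{-1}\ge1-\varepsilon$. Section \ref{sec:construction} provides the data (B1)--(B3) for this value of $\kappa$.

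Let $H\le F$ have index $d$. By Lemma \ref{lem:basic}, $\Delta_H^+$ is a torsion-free non-arithmetic lattice of covolume at most $2dv_0$. By Propositions \ref{prop:small} and \ref{prop:criterion}, its cusp set is $\Cq$ and its height function satisfies the inequalities of Theorem \ref{thm:heights}.

By Theorem \ref{thm:free} and Proposition \ref{prop:classes}, the lattices $\Delta_H^+$ with $[F:H]=d$ represent at least $d^{d/2}C^{-d}$ commensurability classes. Take $d=\lfloor v/(2v_0)\rfloor$. For any $a<1/(4v_0)$, this number exceeds $v^{av}$ once $v$ is large enough.
\end{proof}

\begin{remark}
All the lattices constructed above lie in the single group $G(\QQ)$, so they are quasi-arithmetic in the sense of Vinberg (see \cite{Th}). Thus for $n\ge4$ the growth type $v^v$ is already attained by the commensurability classes of quasi-arithmetic lattices attached to any one isotropic rational form.
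\end{remark}

\end{document}
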